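\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathcal E}\newcommand{\HH}{\mathcal H}
\newcommand{\UU}{\mathcal U}\newcommand{\WW}{\mathcal W}
\newcommand{\chat}{\widehat c}
\newcommand{\FR}{\mathrm{ind_{FR}}}\newcommand{\EH}{\mathrm{ind_{EH}}}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{Question}[MainThm]{Question}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}

\title[Local maximizers of capacity ratios]{Local maximizers of the higher capacity ratios in every dimension}
\author{Claude}
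\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $C^2$-local maximizers of all the Ekeland-Hofer capacity ratios among smooth star-shaped domains of any dimension: they are the Besse domains, for an explicit set of indices. The topology is sharp, since there are no local maximizers in the $C^{1,\varrho}$ topology for any $\varrho<1$. We also show that the Viterbo conjecture has smooth convex counterexamples arbitrarily $C^{1,\varrho}$-close to the round ball.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Local versions of the Viterbo conjecture}
Let $n\geq2$, and equip $\C^n$ with the forms $\lambda=\frac12\sum(x_jdy_j-y_jdx_j)$ and $\omega=d\lambda$. A \emph{smooth star-shaped domain} is a set $B=\{h\leq1\}$, where $h$ is positively 2-homogeneous, and smooth and positive outside the origin. We call $B$ a \emph{smooth convex body} if $\partial B$ is positively curved. The $C^r$ topologies on these domains are those of $h|_{S^{2n-1}}$. The Ekeland-Hofer capacities $c_1\leq c_2\leq\dots$ of \cite{EH90} define the \emph{capacity ratios}
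\[
\chat_k(B)=\frac{c_k(B)}{\vol(B)^{1/n}},\qquad \vol(B)=\int_B\omega^n .
\]

Viterbo \cite{Vit00} conjectured that the round ball maximizes $\chat_1$ among convex bodies. Haim-Kislev and Ostrover \cite{HKO24} disproved this with a product of two pentagons. Near the ball, however, the conjecture is true. In the $C^3$ topology this is due to Abbondandolo, Bramham, Hryniewicz, and Salom\~ao \cite{ABHS18} for $n=2$, and to Abbondandolo and Benedetti \cite{AB23} for all $n$. Abbondandolo, Benedetti, and Edtmair \cite{ABE25} improved the topology to $C^2$.

The higher ratios were studied by Baracco, Bernardi, Lange, and Mazzucchelli \cite{BBLM26}. They proved that, for $n=2$, the $C^3$-local maximizers of $\chat_k$ are the domains symplectomorphic to certain rational ellipsoids. Their proof rests on a systolic inequality of Abbondandolo, Lange, and Mazzucchelli \cite{ALM22} for contact 3-manifolds. Here we remove the restriction on the dimension and find the sharp topology.

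\subsection{Main results}
Let $\phi^t$ be the Reeb flow of $(\partial B,\lambda)$, and $\sigma(\partial B)$ the set of its positive periods, iterates included. The domain $B$ is \emph{Besse} if all Reeb orbits are closed. They then have a minimal common period $\tau=\tau(B)$ by \cite{Wad75}, and each $\fix(\phi^t)$ is empty or a connected manifold of odd dimension \cite{GRT25}. We write this dimension as $2d(t)-1$, with $d(t)=0$ in the empty case, and set
\[
D(t):=\sum_{0<s\leq t}d(s),\qquad K(B):=\big\{D(m\tau)-n+1\ \big|\ m\geq1\big\}.
\]
For instance, the ellipsoid $E(a)=\{\sum\pi|z_j|^2/a_j\leq1\}$ is Besse when all the ratios $a_i/a_j$ are rational, and then $D(m\tau)=\sum m\tau/a_j$. We shall see that $K(B)$ consists of the first indices $k$ at which $c_k(B)$ reaches the values $m\tau$, in agreement with the notation of \cite{BBLM26}.

\begin{MainThm}\label{mt:A}
Let $n\geq2$ and $k\geq1$. For a smooth star-shaped domain $B\subset\C^n$, the following are equivalent.
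\begin{itemize}
\item[$(i)$] $B$ is a local maximizer of $\chat_k$ in the $C^\infty$ topology.
\item[$(ii)$] $B$ is a local maximizer of $\chat_k$ in the $C^2$ topology.
\item[$(iii)$] $B$ is Besse and $k\in K(B)$.
\end{itemize}
In this case, every $A$ that is sufficiently $C^2$-close to $B$ and satisfies $\chat_k(A)=\chat_k(B)$ is the image of a dilation of $B$ under a symplectomorphism of $\C^n$.
\end{MainThm}

For $n=2$, Besse domains are symplectomorphic to rational ellipsoids \cite[Prop.~3.7]{BBLM26}, so we recover the main theorem of \cite{BBLM26} with $C^2$ in place of $C^3$. The topology cannot be weakened further on the H\"older scale.

\begin{MainThm}\label{mt:B}
For all $n\geq2$, $k\geq1$, and $\varrho<1$, the ratio $\chat_k$ has no local maximizer on the space of smooth star-shaped domains of $\C^n$ with the $C^{1,\varrho}$ topology.
\end{MainThm}

For the systolic ratio near a Zoll contact form, $C^1$-small counterexamples were given in \cite[Prop.~3]{ABE25}. Such constructions use large negative twists, which convexity forbids. One could therefore hope that the local inequalities hold in the Hausdorff topology among convex bodies. They do not.

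\begin{MainThm}\label{mt:C}
Let $n\geq2$, $k\geq1$, and let $E=E(a)\subset\C^n$ be an ellipsoid. If $E$ is a round ball, assume that $k\notin\{n+1,2n+1,\dots\}$. Then there are smooth convex bodies $B_j$, converging to $E$ in the $C^{1,\varrho}$ topology for all $\varrho<1$, such that $\chat_k(B_j)>\chat_k(E)$.
\end{MainThm}

For $k=1$, this gives counterexamples to the Viterbo conjecture arbitrarily close to the ball. Matijevi\'c \cite{Mat25} asked whether generalized Zoll convex bodies are local maximizers in the Hausdorff topology; without a symmetry assumption, the answer is thus negative. For $k=n=2$, it shows that $E(1,2)$ does not maximize $\chat_2$ among convex bodies. As explained in the introduction of \cite{ABE25}, it follows that the 2-normalized capacities do not all coincide on convex domains of $\C^2$, a possibility left open there.

\subsection{Open questions}
We do not know whether every Besse domain is symplectomorphic to an ellipsoid when $n\geq3$, see \cite{MR23}. By Theorem~\ref{mt:A}, this problem is equivalent to asking whether all local maximizers of the ratios $\chat_k$ are symplectomorphic to ellipsoids. Our methods also leave the following open.

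\begin{Question}
Is the round ball a Hausdorff-local maximizer of $\chat_k$ among convex bodies for some $k\in\{n+1,2n+1,\dots\}$? Is it one for $k=1$ among centrally symmetric convex bodies?
\end{Question}

\subsection{Outline of the proofs}
Following the strategy of \cite{AB23,ABE25} for Zoll forms, we associate with each domain $A$ near a Besse domain $B$ a function $S$ on $\partial B$, invariant under the Reeb flow. Its minimum bounds $\vol(A)$ from below. A deformation argument shows that $c_k(A)$ is a critical value of $S$, and Lusternik-Schnirelmann theory shows that it is the minimum when $k\in K(B)$.

This requires the values $c_k(B)$ for an arbitrary Besse domain. Gutt, Ramos, and Tanny \cite{GRT25} computed the Gutt-Hutchings capacities of such domains. The identification of the two sequences of capacities in \cite{GR24} has recently been called into question \cite[Sect.~1.2]{LZ26}, so we compute the $c_k(B)$ directly, using only a topological result from \cite{GRT25}.

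Theorems~\ref{mt:B} and~\ref{mt:C} are proved by inserting a small Hamiltonian plug along a closed orbit, as in \cite{ABHS18}. The new point is that the plug can be convex. For the ball, it comes from an elementary inequality between two piecewise linear functions (Lemma~\ref{l:PL}).

\subsection{Organization of the paper}
Section~\ref{s:near} studies contact forms close to a Besse one. In Section~\ref{s:EH} we compute the capacities of Besse domains and prove Theorem~\ref{mt:A}. Section~\ref{s:plugs} contains the proofs of Theorems~\ref{mt:B} and~\ref{mt:C}. A linking lemma is proved in Appendix~\ref{a:link}.

\section{Contact forms close to a Besse one}\label{s:near}

\subsection{A normal form}
Let $(N,\alpha_0)$ be a closed connected contact manifold of dimension $2n-1$, with Reeb vector field $R_0$ and Reeb flow $\theta_t$. Assume that $\theta_1=\mathrm{id}$. This action of $S^1=\R/\Z$ need not be free or effective. We fix an invariant metric for which $R_0$ is a unit normal to $\xi=\ker\alpha_0$ and $|\iota_vd\alpha_0|=|v|$ for all $v\in\xi$. The orbits of $\theta_t$ are geodesics. Implicit constants depend only on these data.

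For a smooth 1-form $\beta$ we set $\|\beta\|=\|\beta\|_{C^0}+\|d\beta\|_{C^0}$ and $\vol(\beta)=\int_N\beta\wedge d\beta^{n-1}$. We call $(\beta,V)$ an \emph{$\epsilon$-pair} if $V$ is a smooth invariant section of $\xi$ and
\[
\|\beta-\alpha_0\|\leq\epsilon,\qquad \|V\|_{C^1}\leq\epsilon,\qquad
|\iota_{R_0}d\beta-\iota_Vd\alpha_0|\leq\epsilon|V|\ \text{ pointwise}.
\]
We then write $\bar\beta=\int_0^1\theta_t^*\beta\,dt$ and $S=\bar\beta(R_0)$. Since $\iota_{R_0}d\bar\beta=-dS$, averaging gives
\begin{equation}\label{e:dS}
|dS+\iota_Vd\alpha_0|\leq\epsilon|V| .
\end{equation}
For $\epsilon<1$, the critical set of $S$ is therefore $V^{-1}(0)$. The next lemma is a version of a theorem of Bottkol \cite{Bot80}, compare \cite{AB23}.

\begin{Lemma}\label{l:normal}
Let $\epsilon>0$. For every contact form $\alpha$ sufficiently $C^2$-close to $\alpha_0$ there are an isotopy $(u_s)_{s\in[0,1]}$ of $N$, with $u_0=\mathrm{id}$ and $\|u_s^*\alpha-\alpha_0\|\leq\epsilon$, and a vector field $V$ such that $(u_1^*\alpha,V)$ is an $\epsilon$-pair. If $V\equiv0$, the function $u_1^*\alpha(R_0)$ is invariant.
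\end{Lemma}

\begin{proof}
The Reeb vector field $R$ of $\alpha$ is $C^1$-close to $R_0$. For $x\in N$ put $e_{x,t}=\theta_t\circ\exp_x$, and consider the equation
\begin{equation}\label{e:LS}
\dot\zeta(t)-\big(e_{x,t}^*(\rho R-R_0)\big)(\zeta(t))-v=0 .
\end{equation}
The unknowns are a loop $\zeta\in C^1(S^1,T_xN)$ with zero mean, $\rho\in\R$, and $v\in\xi_x$. The left-hand side, with values in $C^0(S^1,T_xN)$, is a $C^1$ function of the unknowns, of $x$, and of $R$ in the Banach space of $C^1$ vector fields. For $R=R_0$ it vanishes at $(0,1,0)$. Its derivative there is the isomorphism $(\zeta,\rho,v)\mapsto\dot\zeta-\rho R_0(x)-v$. The implicit function theorem gives a unique solution $(\zeta_x,\rho(x),V(x))$ near $(0,1,0)$. It is smooth in $x$, and as a function of $x$ it tends to $(0,1,0)$ in $C^1$ as $R\to R_0$ in $C^1$.

By uniqueness, $\rho$ and $V$ are invariant and $\zeta_{\theta_sx}(t)=d\theta_s\,\zeta_x(s+t)$. The maps $u_s(x)=\exp_x(s\zeta_x(0))$ are $C^1$-close to the identity, and $u=u_1$ satisfies $u(\theta_tx)=e_{x,t}(\zeta_x(t))$. Differentiating at $t=0$ and using \eqref{e:LS}, we get
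\[
du(R_0)=\rho\,R\circ u+V',\qquad V'(x):=d\exp_x(\zeta_x(0))V(x).
\]
Hence $\iota_{R_0}u^*d\alpha=d\alpha(V',du\,\cdot)=\iota_Vd\alpha_0+o(1)|V|$ as $\alpha\to\alpha_0$. If $V\equiv0$, then $u^*\alpha(R_0)=\rho$.
\end{proof}

Fix $\delta>0$ such that $2\delta$ is less than the injectivity radius and $1$ is the only period of $R_0$ in $[1-2\delta,1+2\delta]$. Set $I=[1-\delta,1+\delta]$.

\begin{Lemma}\label{l:short}
If $\epsilon$ is small and $(\beta,V)$ is an $\epsilon$-pair, the closed Reeb orbits of $\beta$ with period in $I$ are, up to parametrization, the loops $(\theta_tx)_{t\in[0,1]}$ with $dS(x)=0$. The period of such a loop is $S(x)$.
\end{Lemma}

\begin{proof}
Define $W\in\xi$ by $\iota_Wd\beta|_\xi=-\iota_{R_0}d\beta|_\xi$. Then $R_0+W$ spans $\ker d\beta$, and $W=-V+O(\epsilon)|V|$. So the loops in the statement are Reeb orbits of period $S(x)$.

Conversely, a Reeb orbit with period in $I$ is a reparametrization of an orbit $\gamma$ of $R_0+W$ with a period $T\in[1-2\delta,1+2\delta]$. Let $x=\gamma(0)$. The curve $y(t)=\theta_{-t}\gamma(t)$ satisfies $\dot y=-V(y)+O(\epsilon)|V(y)|$. In normal coordinates at $x$, the bound $\|V\|_{C^1}\leq\epsilon$ and Gr\"onwall's inequality give
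\[
y(T)=-TV(x)+O(\epsilon)|V(x)| .
\]
On the other hand $y(T)=\theta_{1-T}x$ has coordinates $(1-T)R_0(x)\perp V(x)$. Hence $V(x)=0$ and $T=1$.
\end{proof}

\subsection{The volume}

\begin{Prop}\label{p:vol}
If $\epsilon$ is small and $(\beta,V)$ is an $\epsilon$-pair, then
\[
\vol(\beta)\geq(\min S)^n\vol(\alpha_0),
\]
and equality implies that $S$ is constant.
\end{Prop}

\begin{proof}
We first claim that
\begin{equation}\label{e:Glaeser}
|V|^2\leq8\epsilon\,(S-\min S).
\end{equation}
Indeed, starting from $x$, follow the steepest descent of $S$ for a length $|V(x)|/2\epsilon$. Along the way $|V|\geq|V(x)|/2$, so $|dS|\geq|V(x)|/4$ by \eqref{e:dS}. Thus $S$ drops by at least $|V(x)|^2/8\epsilon$.

Let $\Omega=\alpha_0\wedge d\alpha_0^{n-1}$. Along any path of 1-forms we have
\begin{equation}\label{e:dvol}
\tfrac d{ds}\vol(\beta_s)=n\int_N\dot\beta_s\wedge d\beta_s^{n-1}.
\end{equation}
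Let $\alpha_1=\bar\beta/S$. The forms $\alpha_1-\alpha_0$, $d\alpha_0$, and $d\alpha_1$ are annihilated by $\iota_{R_0}$, so \eqref{e:dvol} gives $\vol(\alpha_1)=\vol(\alpha_0)$. Since $\alpha_1\wedge d\alpha_1^{n-1}=(1+O(\epsilon))\Omega$, we obtain
\[
\vol(\bar\beta)-(\min S)^n\vol(\alpha_0)=\int_N\big(S^n-(\min S)^n\big)\,\alpha_1\wedge d\alpha_1^{n-1}\geq\int_N(S-\min S)\,\Omega .
\]

Next, $\beta-\bar\beta=\int_0^1t\,\frac d{dt}\theta_t^*\beta\,dt$. By Cartan's formula this is the sum of an exact form and
\[
\eta=\int_0^1t\,\theta_t^*(\iota_{R_0}d\beta)\,dt,\qquad \eta(R_0)=0,\qquad \eta=O(|V|).
\]
For $\beta_s=(1-s)\bar\beta+s\beta$ we have $\iota_{R_0}d\beta_s=O(|V|)$. Contracting with $R_0$ shows that the top-degree form $\eta\wedge d\beta_s^{n-1}$ is $O(|V|^2)$. By \eqref{e:dvol} and \eqref{e:Glaeser},
\[
|\vol(\beta)-\vol(\bar\beta)|\leq O(\epsilon)\int_N(S-\min S)\,\Omega .
\]
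The two estimates together prove the proposition.
\end{proof}

\subsection{Capacities near a Besse domain}\label{ss:mu}
In this subsection we use only the following properties of $c_k$ on smooth star-shaped domains \cite{EH90}.
\begin{itemize}
\item \textbf{(Monotonicity)} $c_k(A)\leq c_k(B)$ if $A\subset B$.
\item \textbf{(Conformality)} $c_k(rB)=r^2c_k(B)$.
\item \textbf{(Spectrality)} $c_k(B)\in\sigma(\partial B)$.
\end{itemize}
The first two imply that $c_k$ is $C^0$-continuous.

Let $B$ be a Besse domain such that $c_k(B)=1$ is a common period, and let $(N,\alpha_0)=(\partial B,\lambda)$. For a smooth $f:N\to(0,\infty)$ we set $B_f=\{rx\mid x\in N,\ 0\leq r\leq\sqrt{f(x)}\}$. Its boundary is strictly contactomorphic to $(N,f\alpha_0)$, and $\vol(B_f)=\vol(f\alpha_0)$.

If $\|\beta-\alpha_0\|$ is small, the segment from $\alpha_0$ to $\beta$ consists of contact forms. Gray's isotopy along it identifies $\beta$ with a form $f_\beta\alpha_0$. The identification and $f_\beta$ vary smoothly in smooth families, and $f_\beta=f$ if $\beta=f\alpha_0$. Thus $c_k(\beta):=c_k(B_{f_\beta})$ is a period of $\beta$ that varies continuously along smooth paths.

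\begin{Prop}\label{p:mu}
\begin{itemize}
\item[$(i)$] Every smooth invariant function $w$ on $N$ has a critical value $\mu_k(w)$ such that $c_k(B_{1+sw})=1+s\mu_k(w)$ for all small $s\geq0$. The map $\mu_k$ is monotone, and $\mu_k(aw+b)=a\mu_k(w)+b$ for $a\geq0$ and $b\in\R$.
\item[$(ii)$] Let $f$ be sufficiently $C^2$-close to $1$, and let $(\beta,V)$ be the pair that Lemma~\ref{l:normal} associates with $\alpha=f\alpha_0$. Then $c_k(B_f)=\mu_k(S)$.
\end{itemize}
\end{Prop}

\begin{proof}
(i) Define $V_w\in\xi$ by $\iota_{V_w}d\alpha_0=-dw$. For small $s>0$, Lemma~\ref{l:short} applies to the pair $((1+sw)\alpha_0,sV_w)$. So the continuous function $s\mapsto(c_k(B_{1+sw})-1)/s$ takes values among the critical values of $w$, and it is constant by Sard's theorem. The other claims follow from monotonicity and conformality.

(ii) Join $\alpha$ to $\beta$ by the path $u_s^*\alpha$, and $\beta$ to $S\alpha_0$ by a segment. By \eqref{e:dS}, each form on this segment makes an $O(\epsilon)$-pair with $V$, and its averaged function is $S$. By Lemma~\ref{l:short}, the periods in $I$ of any form on the two paths are the critical values of $S$. These form a compact null subset of the interior of $I$. Since $c_k(\alpha)\in I$, the capacity is constant along both paths, and $c_k(B_f)=c_k(B_S)$.

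Finally, $((1+s(S-1))\alpha_0,sV)$ is an $O(\epsilon)$-pair for all $s\in[0,1]$. The argument of (i) for $w=S-1$ is therefore valid up to $s=1$, and gives $c_k(B_S)=\mu_k(S)$.
\end{proof}

\section{The Ekeland-Hofer capacities}\label{s:EH}

\subsection{The variational setting}
We use the definitions of \cite{EH90}, in the form given in \cite[Sect.~3.1]{BBLM26}. Hamiltonian vector fields are $X_H=J\nabla H$, where $J=i$. Cohomology is that of Alexander-Spanier, with rational coefficients. The Fadell-Rabinowitz index $\FR(X)$ of an $S^1$-space is the least $j$ such that $e^j=0$ in $H^*_{S^1}(X)$, where $e$ generates $H^2(BS^1)$.

The space $\EE=W^{1/2,2}(S^1,\C^n)$ splits as $\EE_-\oplus\EE_0\oplus\EE_+$ according to the sign of the Fourier modes. It carries the quadratic form $a(\gamma)=\pi\sum_jj|\gamma_j|^2$ and the circle action by time shifts. Let $\mathcal D$ be the group of equivariant homeomorphisms
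\[
\Theta(\gamma)=e^{\theta_-(\gamma)}\gamma_-+\gamma_0+e^{\theta_+(\gamma)}\gamma_++\mathcal K(\gamma),
\]
where $\theta_\pm$ and $\mathcal K$ are continuous, map bounded sets to precompact sets, and vanish on $\{a\leq0\}$ and outside a ball. Let $S_+$ be the unit sphere of $\EE_+$. For an invariant set $\WW$, the index $\EH(\WW)$ is the minimum of $\FR(\UU)$ over all $\Theta\in\mathcal D$ and all invariant open sets $\UU\supset\WW\cap\Theta(S_+)$.

A smooth Hamiltonian $H\geq0$ is \emph{admissible} for $B$ if it vanishes near $B$ and equals $r|z|^2$ outside a compact set, with $r>\pi$ and $r\notin\pi\Z$. With $\Phi_H(\gamma)=a(\gamma)-\int_0^1H(\gamma)\,dt$, one defines
\[
c_k(H)=\inf\big\{c\ \big|\ \EH(\{\Phi_H<c\})\geq k\big\},\qquad c_k(B)=\inf_Hc_k(H).
\]
The value $c_k(H)$ is non-increasing in $H$. We need one more standard property, a consequence of the deformation lemma and of the subadditivity of $\FR$, see \cite{EH90,GGM21}.
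\begin{itemize}
\item \textbf{(Lusternik-Schnirelmann)} If $c_k(H)=c_{k+j}(H)<\infty$ with $j\geq0$, the critical set of $\Phi_H$ at this level has Fadell-Rabinowitz index at least $j+1$.
\end{itemize}
The following is a variant of \cite[Theorem~1.5]{GGM21}.

\begin{Lemma}\label{l:LS}
Let $A=\{h\leq1\}$ be a smooth star-shaped domain, and $t$ an isolated point of $\sigma(\partial A)$. Then $t$ occurs at most $\FR(\fix(\phi^t))$ times in the sequence $c_k(A)$.
\end{Lemma}

\begin{proof}
Given a small $\epsilon>0$ and a large $L$, choose a smooth convex $f$ that vanishes on $[0,1+\epsilon]$, has $f''>0$ on $(1+\epsilon,1+2\epsilon)$, and equals $Ls-L'$ for $s\geq1+2\epsilon$. Note that $L'>L$. Choose $r\notin\pi\Z$ with $r|z|^2\geq Lh$. We modify $f\circ h$ twice outside $\{h\leq2\}$. First we interpolate from $Lh-L'$ to $r|z|^2-L'$ with a non-decreasing radial cut-off. Farther out we pass from $r|z|^2-L'$ to $r|z|^2$ radially, so slowly that no 1-periodic orbits appear. The resulting admissible Hamiltonians $H$ eventually dominate any given one. Hence $c_k(H)\to c_k(A)$ as $\epsilon\to0$ and $L\to\infty$.

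The action of a 1-periodic orbit is $\int(\frac12dH(z)z-H)\,dt$. From the level $h=1+2\epsilon$ up to the second modification, the integrand is at least $L'$. So the critical points with action in $(0,L)$ are the orbits on the levels $h=s$ with $t':=f'(s)\in\sigma(\partial A)$. Their action $sf'(s)-f(s)$ lies in $[t',(1+2\epsilon)t']$. As $t$ is isolated, there is only one critical value near $t$, and its critical set is equivariantly homeomorphic to $\fix(\phi^t)$. If $c_k(A)=c_{k+j}(A)=t$, both $c_k(H)$ and $c_{k+j}(H)$ equal this critical value, and the Lusternik-Schnirelmann property applies.
\end{proof}

\subsection{Besse domains}
Gutt, Ramos, and Tanny \cite[Theorem~4]{GRT25} proved that, for a Besse star-shaped domain, each non-empty $N_t:=\fix(\phi^t)$ is a $\Z/2$-homology sphere. Being a contact submanifold, $N_t$ is orientable, so it is a rational homology sphere. The Gysin sequence gives
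\begin{equation}\label{e:strata}
H^*_{S^1}(N_t)\cong\Q[e]/(e^{d(t)}).
\end{equation}

\begin{Thm}\label{t:Besse}
If $B$ is a Besse star-shaped domain, every $t>0$ occurs exactly $d(t)$ times in the sequence $c_k(B)$. In particular, $k\in K(B)$ if and only if $k$ is the first index at which the sequence reaches some multiple of $\tau(B)$, and then $c_k(B)=c_{k+n-1}(B)$.
\end{Thm}

The proof uses a perfectness argument, in the spirit of the one in \cite{MR23} for the Clarke functional of a convex body.

\begin{proof}
The set $\sigma=\sigma(\partial B)$ is discrete and contains every $c_k(B)$. By Lemma~\ref{l:LS} and \eqref{e:strata}, each $t$ occurs at most $d(t)$ times. It thus suffices to prove that $c_{D(t)}(B)\leq\kappa^2t$ whenever $t>\min\sigma$, $t\notin\sigma$, and $\kappa\in(1,2)$.

\emph{Step 1: reduction to finite dimension.}
Write $B=\{h\leq1\}$. Choose $b>1$ with $2b^{-1}|z|^2\leq h\leq\frac12b|z|^2$, and $L>b^2t$ outside $\sigma$. For $s\in[0,4L]$ set
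\[
Q_s(\gamma)=a(\gamma)-s\int_0^1h(\gamma)\,dt .
\]
Let $F=F_\ell\subset\EE$ be the span of the modes $|j|\leq\ell$, with $\ell$ large. Below, $x\in F$ and $y_\pm\in\EE_\pm\cap F^\perp$, so that $\pm a(y_\pm)\geq\pi\ell\|y_\pm\|_{L^2}^2$. Since $\sqrt h$ is Lipschitz, $h(z+z')\leq\kappa h(z)+C|z'|^2$. For large $\ell$ this yields
\begin{equation}\label{e:inter}
Q_s(x+y_+)\geq Q_{\kappa s}(x),\qquad Q_{\kappa s}(x+y_-)\leq Q_s(x).
\end{equation}

Since $\nabla h$ is Lipschitz, $Q_s(x+y_++y_-)$ is uniformly convex in $y_+$ and uniformly concave in $y_-$. As in the reduction of Amann and Zehnder \cite{AZ80}, it has a unique saddle point $y_s(x)\in F^\perp$, and we set $q_s(x)=Q_s(x+y_s(x))$. This function is invariant, 2-homogeneous in $x$, and locally $C^{1,1}$ in $(s,x)$. The map $y_s(x)$ is continuous with values in $W^{1,2}$. By the implicit function theorem, $q$ is smooth wherever the loop $x+y_s(x)$ avoids the origin. Moreover $\partial_sq_s(x)=-\int h(x+y_s(x))\,dt<0$ for $x\neq0$, and \eqref{e:inter} gives $Q_{\kappa s}\leq q_s\leq Q_{s/\kappa}$ on $F$. In the unit sphere $S(F)$ consider
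\[
X_s=\{q_s\leq0\},\qquad Y_s=\{a(x)\leq s\|x\|^2_{L^2}\}.
\]
Then $X_s\subset Y_{bs}\subset X_{b^2s}$ whenever $b^2s\leq L$.

\emph{Step 2: Morse theory.}
The equation $q_{\rho(x)}(x)=0$ defines a locally $C^{1,1}$ function $\rho$ on $X_L\setminus X_0$, and $X_s=X_0\cup\{\rho\leq s\}$. By Euler's identity, the critical points of $\rho$ at level $s$ are the zeros of $dq_s$ in $S(F)$. They correspond to the rays of non-zero 1-periodic orbits of $sh$, and so form a copy of $N_s$. Since $\phi^s$ has finite order, this critical manifold is Morse-Bott.

We claim that its negative bundle is orientable and of even rank. At an orbit $\gamma$ in $\partial B$, the Hessian of $Q_s$ is
\[
G_\gamma(\zeta)=\int_0^1\omega(\zeta,\nabla_t\zeta)\,dt,\qquad \nabla_t=\partial_t-sJ\nabla^2h(\gamma).
\]
The flow of $h$ is periodic, so it preserves some $\omega$-compatible almost complex structure $J'$ on $\C^n\setminus\{0\}$. As $J'$ commutes with $\nabla_t$, we have $G_\gamma(J'\zeta)=G_\gamma(\zeta)$. Write $J'=gJg^{-1}$, with $g(z)$ symplectic, symmetric, and positive. The forms $\zeta\mapsto G_\gamma(g(\gamma)^r\zeta)$, for $r\in[0,1]$, all have the same nullity. They differ from $2a$ by zeroth order terms that are bounded uniformly in $r$, $\gamma$, and $s\leq L$. For large $\ell$, their saddle point reductions to $F$ therefore form a continuous family of constant nullity. At $r=0$ this is the Hessian of $q_s$, and at $r=1$ it is $J$-invariant. The negative bundle is thus isomorphic to a complex vector bundle, which proves the claim.

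By the Thom isomorphism and \eqref{e:strata}, the group $H^*_{S^1}(X_{s+\epsilon},X_{s-\epsilon})$ has dimension $d(s)$ for small $\epsilon$, and is concentrated in even degrees.

\emph{Step 3: conclusion.}
Let $S_0=S(\EE_0)$ and $M_s=H^*_{S^1}(X_s,S_0)$. Each $Y_s$ deformation retracts equivariantly onto a sphere $S(W\oplus\EE_0)$, where $W\subset F$ is a sum of non-zero modes. Its cohomology relative to $S_0$ is $\Q[e]/(e^{\dim_\C W})\cdot\nu$, where $\nu$ is the restriction of a generator of $H^{2n}_{S^1}(S(F),S_0)$.

For small $s>0$, consider the inclusions
\[
S\big((\EE_-\cap F)\oplus\EE_0\big)\subset X_s\subset Y_{bs}\subset X_{b^2s}.
\]
The composition of any two consecutive ones is an equivariant homotopy equivalence. So $M_s$ has dimension $n\ell$ and is concentrated in even degrees. By Step 2, all the long exact sequences at the critical levels split. Hence $\dim M_t=n\ell+D(t)$, and $M_L\to M_t$ is onto. This map factors through $H^*_{S^1}(Y_{bt},S_0)$, so $\nu$ generates $M_t$ over $\Q[e]$. Therefore $e^{n\ell+D(t)-1}\nu\neq0$ in $M_t$.

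Lemma~\ref{l:link} now gives $\EH(\WW)\geq D(t)$ for $\WW=\{q_t\leq0\}\oplus(\EE_-\cap F^\perp)$. With $t'=\kappa^2t$, we have $Q_{t'}\leq0$ on $\WW$ by \eqref{e:inter}. For each $\epsilon>0$ there is an admissible $H\geq t'h-t'-\epsilon$, and then $\Phi_H\leq t'+\epsilon$ on $\WW$. Hence $c_{D(t)}(B)\leq t'$.
\end{proof}

\subsection{Local maximizers of the capacity ratios}
We shall use \cite[Lemma~3.10]{BBLM26}, which builds on an argument of \'Alvarez Paiva and Balacheff \cite{APB14}. It states that, in any dimension, a $C^\infty$-local maximizer $B$ of $\chat_k$ is Besse, and that $c_k(B)$ is a common period of its Reeb orbits.

\begin{proof}[Proof of Theorem~\ref{mt:A}]
Clearly (ii) implies (i). Under either (i) or (iii), $B$ is Besse and $c_k(B)$ is a common period, which we normalize to 1. We use the notation of Section~\ref{ss:mu}.

For an orbit $\gamma\subset N$ and a small $r>0$, set $w_\gamma=\chi(\dist(\cdot,\gamma)^2)$, where $\chi(0)=0$, $\chi'>0$ on $[0,r)$, and $\chi=1$ on $[r,\infty)$. This invariant function has only the critical values 0 and 1, so $\mu_k(w_\gamma)\in\{0,1\}$. Let $A_s=B_{1+sw_\gamma}$ with $s>0$ small. By Lemma~\ref{l:short}, the only periods of $\partial A_s$ in $I$ are $1$ and $1+s$, with fixed sets $\gamma$ and $\{w_\gamma=1\}$. The first set has Fadell-Rabinowitz index 1. The second has index at most $n-1$, since its quotient is a proper closed subset of the connected $(2n-2)$-dimensional orbifold $N/S^1$.

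Assume (i). If $\mu_k(w_\gamma)=1$, then $A_s\subsetneq B_{1+s}$ have the same capacity, so $\chat_k(A_s)>\chat_k(B)$ for all small $s$. This is excluded, and so $c_k(A_s)=1$. If $k\geq2$ and $c_{k-1}(B)=1$, monotonicity gives $c_{k-1}(A_s)=c_k(A_s)=1$, contradicting Lemma~\ref{l:LS}. Hence $k\in K(B)$ by Theorem~\ref{t:Besse}.

Assume (iii), so that $c_{k+n-1}(B)=1$. If $\mu_k(w_\gamma)=1$, monotonicity gives $c_k(A_s)=c_{k+n-1}(A_s)=1+s$, again contradicting Lemma~\ref{l:LS}. So $\mu_k(w_\gamma)=0$ for every $\gamma$. Now let $A=B_f$ be $C^2$-close to $B$, and let $\beta$ and $S$ be as in Proposition~\ref{p:mu}(ii). If $S$ attains its minimum on $\gamma$, then $S\leq\min S+Cw_\gamma$ for some $C>0$. Proposition~\ref{p:mu} implies
\[
c_k(A)=\mu_k(S)=\min S .
\]
Since $\vol(A)=\vol(\beta)$, Proposition~\ref{p:vol} gives $\chat_k(A)\leq\chat_k(B)$. This proves (ii).

In case of equality, $S$ is constant. Then $V\equiv0$, and $\beta(R_0)=S$ by Lemma~\ref{l:normal}. All the forms on the segment from $\beta$ to $S\alpha_0$ have Reeb vector field $R_0/S$, so Gray's isotopy along it preserves the contact forms. The two paths in the proof of Proposition~\ref{p:mu}(ii) thus give a path of domains from $A$ to $\sqrt S\,B$, together with a smooth family of strict contactomorphisms from $\partial A$ to their boundaries, starting at the identity. Its 1-homogeneous extension is a Hamiltonian isotopy of $\C^n\setminus\{0\}$. Cutting off the Hamiltonian near the origin gives the required symplectomorphism.
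\end{proof}

\section{Perturbations in weaker topologies}\label{s:plugs}

\subsection{Plugs}
In this section Hamiltonians are smooth functions $G_t(z)$ on $S^1\times\C^{n-1}$, and $\int G$ is their integral with respect to $dt\wedge\omega^{n-1}$. For an integer $m\geq1$, the \emph{action} of an $m$-periodic orbit $z(t)$ is $\int_0^m(\lambda(\dot z)-G_t(z))\,dt$. Let $P_t$ be a Hamiltonian that is a quadratic form in $z$. We call $G$ an \emph{$m$-plug for $P$} if:
\begin{itemize}
\item \textbf{(Support)} $G-P$ has compact support.
\item \textbf{(Volume)} $\int(G-P)>0$.
\item \textbf{(Action)} All $m$-periodic orbits of $G$ have non-negative action.
\end{itemize}
The plug is \emph{convex} if each $G_t$ has positive definite Hessian everywhere. These properties are preserved by the rescaling $G^r_t(z)=r^2G_t(z/r)$.

\begin{Lemma}\label{l:plug}
Let $B$ be a Besse domain with $c_k(B)=m\in\Z$. Suppose that near a closed Reeb orbit $\{s=1,\,z=0\}$ there are coordinates $(t,s,z)\in S^1\times\R\times\C^{n-1}$ in which $\lambda=s\,dt+\lambda_z$ and $B=\{s\leq1-P(z)\}$, where $P=\sum b_j|z_j|^2$. Let $G$ be an $m$-plug for $P$, and define $B^r$ by replacing this inequality with $s\leq1-G^r_t(z)$. Then $B^r\to B$ in $C^{1,\varrho}$ as $r\to0$, for all $\varrho<1$, and $\chat_k(B^r)>\chat_k(B)$ for small $r$.
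\end{Lemma}

\begin{proof}
The function $G^r-P$ is supported in a tube $\{|z|\leq Cr\}$, invariant under both flows, and its $C^{1,\varrho}$ norm is $O(r^{1-\varrho})$. We have
\[
\vol(B^r)=\vol(B)-n\,r^{2n}\textstyle\int(G-P)<\vol(B).
\]
The Reeb orbits of $\partial B^r$ in the tube are, up to parametrization, the curves in $\partial B^r$ with $z$-component $rz(t)$, where $z(t)$ is an orbit of $G$. If $z(t)$ is $j$-periodic with action $\mathcal A$, the period of the Reeb orbit is $j+r^2\mathcal A=j(1+O(r^2))$. The remaining Reeb orbits are those of $\partial B$, whose spectrum is discrete. So $\sigma(\partial B^r)$ misses a fixed interval $[m-\delta,m)$ for all small $r$. Since $c_k(B^r)\to m$, spectrality gives $c_k(B^r)\geq m$.
\end{proof}

The plug in the next proof is adapted from \cite{ABHS18}.

\begin{proof}[Proof of Theorem~\ref{mt:B}]
A $C^{1,\varrho}$-local maximizer $B$ is a $C^\infty$-local maximizer. So it is Besse, and after rescaling $\tau(B)=1$ and $c_k(B)=m\in\Z$. Near a principal orbit the contact form is $dt+\lambda_{z'}$ in suitable coordinates. The symplectization, with $z=\sqrt s\,z'$, gives coordinates as in Lemma~\ref{l:plug} with $P=0$. To reach a contradiction it suffices to find an $m$-plug for $0$.

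Let $j=m+1$. Choose $g\leq0$ vanishing near infinity, with $0\leq g'\leq1/j$, and $g'=1/j$ on $[0,1]$. The $m$-periodic orbits of $g(\pi|z|^2)$ are constant, with action $-mg\geq0$. In $\{\pi|z|^2<1\}$ choose $j$ disjoint balls cyclically permuted by $e^{2\pi i/j}$. Let $H\geq0$ be supported in them and invariant under this rotation, and set
\[
G_t(z)=g(\pi|z|^2)+H(e^{-2\pi it/j}z).
\]
The time-$m$ map sends each ball to a different one. So $G$ has the same $m$-periodic orbits and actions as $g(\pi|z|^2)$. If $\int H$ is large enough, $G$ is an $m$-plug.
\end{proof}

\subsection{Convex plugs from periodic Hamiltonians}
A \emph{positive loop} is a loop $\Gamma_t$ of linear symplectic maps, starting at the identity and generated by a positive definite quadratic Hamiltonian $P_t$. For any loop generated by a quadratic $P$, the orbits of $P_t+H_t\circ\Gamma_t^{-1}$ are the curves $\Gamma_tz(t)$, where $z(t)$ is an orbit of $H$. Corresponding periodic orbits have the same action.

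We write $z_1=p+iq$, so that Hamilton's equations read $\dot q=\partial_pH$ and $\dot p=-\partial_qH$.

\begin{Lemma}\label{l:cut}
Let $P$ generate a positive loop $\Gamma$. Let $U_t(z_1)$ be a Hamiltonian that is invariant under a lattice of $\C$ and has positive mean, and whose $m$-periodic orbits in $\C$ all have positive action. If $P_t\circ\Gamma_t+U_t$ has positive definite Hessian, then $P$ has a convex $m$-plug.
\end{Lemma}

\begin{proof}
Put $M=\max|\nabla U|+1$ and $C=mM^2+\max|U|$. Fix smooth functions $\chi,\psi:\R\to[0,1]$ such that $\chi=1$ on $(-\infty,2]$, $\chi=0$ on $[3,\infty)$, $\psi=1$ on $[1,4]$, and $\psi=0$ outside $[0,5]$. For $R\geq l$ set
\[
H_t(z)=\chi(x)\,U_t(z_1)-C\psi(x),\qquad x=(|z|-R)/l .
\]
The first two derivatives in $z$ of $\chi(x)$ and $\psi(x)$ are $O(1/l)$, uniformly in $R$. For large $l$, the Hessian of $P_t\circ\Gamma_t+H_t$ is therefore positive definite, and $|\nabla H|\leq M$. An $m$-periodic orbit of $H$ has length at most $mM\leq l$. There are three cases.
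\begin{itemize}
\item If the orbit meets $\{2\leq x\leq3\}$, then $\psi=1$ along it. Its action is at least $-(mM)^2+m(C-\max|U|)=0$.
\item If it lies in $\{x>3\}$, it is an orbit of the $C^2$-small autonomous Hamiltonian $-C\psi$. It is then constant \cite{Yor69}, and its action is non-negative.
\item If it lies in $\{x<2\}$, it solves $\dot z=X_U+O(1/l)$, and its $H$-action is at least its $U$-action. As $l\to\infty$, any sequence of such loops subconverges in $C^1$, after translations preserving $U$, to an $m$-periodic orbit of $U$. So the action is positive for large $l$, uniformly in $R$.
\end{itemize}
Fix such an $l$. As $R\to\infty$, the region $\{0\leq x\leq5\}$ has negligible volume compared with $\{x\leq0\}$, and so $\int H>0$. Then $P_t+H_t\circ\Gamma_t^{-1}$ is a convex $m$-plug.
\end{proof}

\begin{Prop}\label{p:two}
Let $P=\pi\sum\nu_j|z_j|^2$, where the $\nu_j$ are positive integers and $\nu_1\geq2$. Then $P$ has a convex $m$-plug for every $m\geq1$.
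\end{Prop}

\begin{proof}
Let $g$ be the even $\frac{13}6$-periodic function with
\[
g(p)=-6p^2\ \text{ on }[0,\tfrac1{12}],\qquad g(p)=\tfrac1{24}-p\ \text{ on }[\tfrac1{12},\tfrac{13}{12}].
\]
The flow of $g(p)$ slides strips of width 1 at speed $\pm1$. Place in each strip a row of discs of radius $\frac12$, at unit spacing, and let them move with the strip. On a disc with moving center $c(t)$, add to $g$ the bump $6(\frac14-|z_1-c(t)|^2)$. The resulting Hamiltonian is 1-periodic in time and lattice-invariant, and its distributional Hessian is at least $-12\,\mathrm{id}$. Its mean is positive, since each bump has Lebesgue integral $3\pi/16>0.58$, whereas $\int_0^{13/12}g\,dp>-0.55$.

Now shrink the discs slightly, mollify $g$ and the bumps with symmetric kernels, and subtract a small constant from $g$. We obtain a smooth $U$ with the same properties, in which $g<0$ and the discs lie where $g'=\pm1$. An orbit starting in a disc travels with it, and is not periodic. The other periodic orbits are constant, with action $-mg>0$. Since $P\circ\Gamma_t=P$ and $12<4\pi\leq2\pi\nu_1$, Lemma~\ref{l:cut} applies.
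\end{proof}

\subsection{A convex plug for the ball}
For $P=\pi|z|^2$ the previous construction is not convex. We shall build a plug for a different positive loop, and then transport it.

Let $V_0:\R\to\R$ be the piecewise linear interpolation of $\frac32q^2-\frac14$ on $\Z$, and $T_0$ that of $\frac12p^2$ on $\frac12\Z$. Both are convex. The periodic functions $V_0-\frac32q^2$ and $T_0-\frac12p^2$ have means $0$ and $\frac1{48}$. We denote Legendre transforms by a star.

\begin{Lemma}\label{l:PL}
For all $q_1,q_2,q_3\in\R$, with $q_4=q_1$, we have
\[
\sum_{j=1}^3T_0^*(q_{j+1}-q_j)\geq\min_{c\in\R}\sum_{j=1}^3V_0(q_j+c).
\]
\end{Lemma}

\begin{proof}
We use the formulas
\[
V_0(q)=\tfrac32q^2-\tfrac32\dist(q,\tfrac12+\Z)^2+\tfrac18,\qquad
T_0^*(v)=\tfrac12v^2-\tfrac12\dist(v,\tfrac12\Z)^2 .
\]
Both sides of the inequality are continuous, symmetric, and invariant under a common translation of the $q_j$. We may assume that the $q_j$ are distinct modulo 1, so that $c\mapsto\sum\lfloor q_j+c\rfloor$ increases by unit jumps. Translating to the point where it jumps from $-2$ to $-1$, and relabeling, we get
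\[
(q_1,q_2,q_3)=(k_1,\ k_2+\tfrac12+u,\ k_3-\tfrac12+v),
\]
with $k_j\in\Z$, $\sum k_j=0$, and $|u|,|v|<\frac12$. Since $\frac12\sum(q_{j+1}-q_j)^2=\frac32\sum q_j^2-\frac12(\sum q_j)^2$, we have
\begin{align*}
\tfrac12\sum(q_{j+1}-q_j)^2-\sum V_0(q_j)&=-\tfrac12(u+v)^2+\tfrac32(\tfrac14+u^2+v^2)-\tfrac38\\
&=\tfrac12\big(u^2+(v-u)^2+v^2\big).
\end{align*}
The differences $q_{j+1}-q_j$ are congruent to $u$, $v-u$, and $-v$ modulo $\frac12\Z$. So the last expression is at least $\frac12\sum\dist(q_{j+1}-q_j,\frac12\Z)^2$, as required.
\end{proof}

\begin{Lemma}\label{l:exotic}
There is a positive loop in $\C^{n-1}$, smoothly homotopic through positive loops to $e^{2\pi it}$, whose Hamiltonian has a convex $1$-plug.
\end{Lemma}

\begin{proof}
We work in the $z_1$-plane. In the remaining coordinates we take the loop $e^{2\pi it}$.

\emph{Step 1: the periodic Hamiltonian.}
Let $\epsilon=1/200$. Mollify $V_0$ and $T_0$, take convex combinations with $\frac32q^2$ and $\frac12p^2$, and subtract constants. This gives smooth functions $V$ and $T$ such that $V-\frac32q^2$ and $T-\frac12p^2$ are 1-periodic, $V''>0$, $T''>0$, and
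\[
V_0-2\epsilon\leq V\leq V_0-\epsilon,\qquad T_0-2\epsilon\leq T\leq T_0-\epsilon .
\]
Let $b_1,\dots,b_6\geq0$ be smooth functions of integral 1, supported in consecutive disjoint subintervals of $(0,1)$. Set
\[
G_t=\sum_{j=1}^3\big(b_{2j-1}(t)V(q)+b_{2j}(t)T(p)\big).
\]
A 1-periodic orbit of $G$ is described by numbers $q_j,p_j$ with $p_j-p_{j-1}=-V'(q_j)$ and $q_{j+1}-q_j=T'(p_j)$. In particular $\sum V'(q_j)=0$, so $c=0$ minimizes $\sum V(q_j+c)$. By Lemma~\ref{l:PL}, the action of the orbit is
\[
\sum T^*(q_{j+1}-q_j)-\sum V(q_j)\geq6\epsilon .
\]

Define $P_t$ like $G_t$, with $\frac32q^2$ and $\frac12p^2$ in place of $V$ and $T$. Its flow $\Gamma_t$ is a loop, because the map $(q,p)\mapsto(p-2q,\,p-3q)$ has order 3. This loop has degree one, as it moves $z_1=i$ once counterclockwise around a rectangle enclosing the origin. On the support of $b_j$, the Hamiltonian $U_t=(G_t-P_t)\circ\Gamma_t$ is $b_j(t)$ times a 1-periodic function of a non-zero integral linear form. So $U$ is $\Z^2$-invariant, with mean at least $\frac3{48}-12\epsilon>0$. Its 1-periodic orbits have the same positive actions as those of $G$.

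\emph{Step 2: making the loop positive.}
For small parameters, consider
\[
R_t=\eta(p^2+q^2)+a_1b_1(t)q^2+a_2b_2(t)p^2+a_3pq .
\]
To first order, the time-one map of $-R$ is that of $-\int_0^1R_t\,dt$. By the implicit function theorem, for small $\eta>0$ there are $a_1,a_2=O(\eta)$ and $a_3=O(\eta^2)$ such that the flow of $-R$ is a loop, which we denote by $g_t^{-1}$. The loop $\Gamma'=g\Gamma$ has degree one and is generated by $P'=(P+R)\circ g^{-1}$. Hence
\[
P'\circ\Gamma'=(P+R)\circ\Gamma,\qquad P'\circ\Gamma'+U=(G+R)\circ\Gamma .
\]
For small $\eta$, the terms with $a_1$ and $a_2$ are absorbed by the positive lower bounds on $V''$ and $T''$, and $\eta(p^2+q^2)+a_3pq$ is positive definite. So both functions have positive definite Hessian, and Lemma~\ref{l:cut} provides a convex 1-plug.

\emph{Step 3: the homotopy.}
What remains is a special case of \cite{Sli01}, and we include the short argument. Write
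\[
\Gamma'_tz_1=\frac{e^{i\vartheta}}{\cos\chi}\,z_1+e^{i\varphi}\tan\chi\ \bar z_1 ,
\]
and regard $(\chi,\varphi)$ as geodesic polar coordinates of a point $\zeta(t)$ in the open unit hemisphere. The Hessian of the generating Hamiltonian has determinant $\det\dot\Gamma'=(\dot\vartheta^2-|\dot\zeta|^2)/\cos^2\chi$. Replacing $\chi$ by $s\chi$, with $s\in[0,1]$, does not increase $|\dot\zeta|$. This deforms $\Gamma'$ through positive loops to $e^{i\vartheta(t)}$, with $\dot\vartheta>0$. Finally we interpolate linearly between $\vartheta(t)$ and $2\pi t$.
\end{proof}

\begin{Prop}\label{p:ball}
The Hamiltonian $\pi|z|^2$ has a convex $1$-plug.
\end{Prop}

\begin{proof}
Divide the homotopy of Lemma~\ref{l:exotic} into finitely many short steps. It suffices to consider two nearby loops $\Gamma$ and $\Gamma'$ in it, with Hamiltonians $P$ and $P'$, and to turn a convex 1-plug $G'$ for $P'$ into one for $P$.

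The map $\Gamma'_t\Gamma_t^{-1}$ is the time-one map of a small autonomous quadratic Hamiltonian $R_t$, which depends smoothly on $t\in S^1$ and has $R_0=0$. Fix a compactly supported $\chi$ equal to 1 near the origin. Let $s\mapsto\psi_t^s$ be the flow of $\chi R_t$, and $\psi_t=\psi_t^1$. The loop $t\mapsto\psi_t\Gamma_t$ is generated by
\[
G^0_t=P_t\circ\psi_t^{-1}+\int_0^1(\chi\,\partial_tR_t)\circ\psi_t^{-s}\,ds .
\]
The difference $G^0-P$ is compactly supported and $C^2$-small, so $G^0$ has positive definite Hessian. Moreover $\int(G^0-P)=\int\chi\,\partial_tR=0$, and $G^0=P'$ near the origin. All orbits of $G^0$ are 1-periodic. They form a connected manifold of critical points of the action, so they all have action zero, like the origin.

Choose a small ball $\Delta$ centered at the origin such that $G^0_t=P'_t$ near $\Gamma'_t(\Delta)$ for all $t$. Rescale $G'$ so that $G'_t-P'_t$ is supported in $\Gamma'_t(\Delta)$, and set $G=G^0+G'-P'$. The orbits of $G$ starting in $\Delta$ are orbits of $G'$, and the others are orbits of $G^0$, with the same actions. Hence $G$ is a convex 1-plug for $P$.
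\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:C}]
If $E$ is not a $C^\infty$-local maximizer of $\chat_k$, there is nothing to prove. By Theorem~\ref{mt:A} we may thus assume that $E$ is rational and $k\in K(E)$. Normalize $a_1\leq\dots\leq a_n=1$, so that $\tau=\tau(E)$ is an integer and $c_k(E)=m\tau$. With $z_n=\sqrt{s/\pi}\,e^{2\pi it}$ and $z=(z_1,\dots,z_{n-1})$, we are in the setting of Lemma~\ref{l:plug}, with $P=\sum_{j<n}\pi|z_j|^2/a_j$.

The Hamiltonian $\tau P$ has a convex $m$-plug $\tau P+H$. Indeed, if $E$ is round, then $\tau=1$, our assumption forces $m=1$, and Proposition~\ref{p:ball} applies. Otherwise the integer $\tau/a_1$ is at least 2, and Proposition~\ref{p:two} applies.

Let $z^0(t)$ be an orbit of $P$ with all coordinates large. It is $\tau$-periodic, and the points $z^0(t+j)$, for $j=0,\dots,\tau-1$, are far apart. Define the 1-periodic Hamiltonian
\[
G_t(z)=P(z)+\frac1\tau\sum_{j=0}^{\tau-1}H_{(t+j)/\tau}\big(z-z^0(t+j)\big).
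\]
The summands have disjoint supports, so $G_t$ has positive definite Hessian. Also $\int(G-P)=\int H>0$. Up to an integer time shift, an orbit of $G$ that meets these supports is $z^0(t)+\zeta(t/\tau)$, where $\zeta$ is an orbit of $\tau P+H$. If it is $m\tau$-periodic, it has the same action as $\zeta$, because $z^0$ lies in the kernel of the quadratic action functional of $P$. The other orbits are those of $P$, and have zero action. So $G$ is a convex $m\tau$-plug for $P$.

It remains to check that the domains $B^r$ of Lemma~\ref{l:plug} are convex. Where it differs from $\partial E$, the boundary $\partial B^r$ is a level set of $\pi|z_n|^2+G^r_t(z)$, with $z_n$ bounded away from 0. The Hessian of this function has a uniformly positive $z$-block, a $z_n$-block equal to $2\pi\,\mathrm{id}+O(r^2)$, and mixed terms $O(r)$. For small $r$, the closed hypersurface $\partial B^r$ is therefore positively curved, and $B^r$ is a smooth convex body.
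\end{proof}

\appendix
\section{A linking lemma}\label{a:link}

The following lemma extends \cite[Prop.~1]{EH90} and \cite[Lemma~3.6]{BBLM26} to cones that do not split off $\EE_-\oplus\EE_0$ as a factor. The Galerkin limit in the proof is taken from these sources, and the topological part is a Borsuk-Ulam argument in the spirit of \cite{FHR82}.

For a closed invariant cone $C$ with $\EE_0\subset C\subset F_\ell$, set
\[
\HH^*(C)=H^*_{S^1}(C\cup\{\infty\},\EE_0\cup\{\infty\})=H^*_c\big((C\setminus\EE_0)/S^1\big).
\]
This is the cohomology $H^*_{S^1}(C\cap S(F_\ell),S_0)$ with degrees raised by one. The quotient $(F_\ell\setminus\EE_0)/S^1$ is the product of $\R^{2n+1}$ with a weighted projective space. Hence $\HH^*(F_\ell)=\Q[e]/(e^{2n\ell})\cdot\nu$, with $\nu$ of degree $2n+1$. We write $\nu$ also for its restrictions.

\begin{Lemma}\label{l:link}
If $k\geq1$ and $e^{n\ell+k-1}\nu\neq0$ in $\HH^*(C)$, then the set $\WW=C\oplus(\EE_-\cap F_\ell^\perp)$ satisfies $\EH(\WW)\geq k$.
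\end{Lemma}

\begin{proof}
For $l>\ell$, write $\WW\cap F_l=C\oplus W$, where $W$ has complex dimension $p=n(l-\ell)$. The Thom isomorphism for the open subset $(C\setminus\EE_0)\times W$, followed by extension by zero, gives a map
\[
i_!:\HH^j(C)\to\HH^{j+2p}(C\oplus W).
\]
It commutes with $e$ and with restriction to subcones. The complement $\EE_0\times(W\setminus\{0\})$ of this open subset has a quotient of dimension $2n+2p-1$, so $i_!$ is injective for $j\geq2n+1$. Taking first $C=F_\ell$, we see that $i_!\nu$ is a non-zero multiple of $e^p\nu$. Therefore
\begin{equation}\label{e:stab}
e^{nl+k-1}\nu\neq0\quad\text{in }\HH^*(\WW\cap F_l).
\end{equation}

Let $\Theta\in\mathcal D$, and let $\Pi_l$ be the orthogonal projection onto $F_l$. Up to a non-zero factor, the class $e^{nl}\nu\in\HH^*(F_l)$ is Poincar\'e dual to $(S_+\cap F_l)/S^1$. So it is supported on $S_+\cap F_l$, that is, it comes from the cohomology relative to the complement of this set. The equivariant map $\psi=\Pi_l\Theta|_{F_l}$ is the identity on $\EE_0$ and outside a compact set. The linear homotopy to the identity shows that $\psi^*$ acts trivially on $\HH^*(F_l)$. Hence $e^{nl}\nu$ is also supported on $\psi^{-1}(S_+)$. By \eqref{e:stab}, $e^{k-1}$ is non-zero on every invariant neighborhood of
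\[
Z_l=\WW\cap F_l\cap\psi^{-1}(S_+).
\]

Consider any sequence $\gamma_l\in Z_l$ with $l\to\infty$. It is bounded, because $\Theta$ is the identity outside a ball. Its components in $\EE_0\oplus\EE_+$ lie in the fixed finite dimensional space $F_\ell$. Its components in $\EE_-$ equal $-e^{-\theta_-(\gamma_l)}(\Pi_l\mathcal K(\gamma_l))_-$, and so form a precompact set. A subsequence thus converges to a point of $\WW\cap\Theta^{-1}(S_+)$. It follows that every invariant open set $\UU\supset\WW\cap\Theta^{-1}(S_+)$ contains $Z_l$ for large $l$, and $\FR(\UU)\geq k$. Since $\mathcal D$ is a group, the lemma follows.
\end{proof}

\end{document}
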